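\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem*{result}{Theorem}
\newtheorem*{local}{Local classification}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\tor}{{\mathfrak t}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\Scal}{\mathit{Scal}}
\newcommand{\Hol}{\mathit{Hol}}
\newcommand{\trace}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\grad}{\mathop{\mathrm{grad}}\nolimits}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Complete weakly Bochner-flat K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
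We classify complete K\"ahler manifolds with co-closed Bochner tensor in all
dimensions. Unless the Ricci tensor is parallel, the universal cover is an
explicit bundle, of one of three types, over a product of K\"ahler--Einstein
manifolds. In particular, on a compact manifold the normalized Ricci form has
order at most one as a hamiltonian $2$-form. This proves a conjecture of
Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman.
\end{abstract}
\maketitle

The Bochner tensor of a K\"ahler manifold $(M,g,J,\omega)$ of dimension
$2m\geq4$ is co-closed exactly when the normalized Ricci form
$\tilde\rho=\rho-\frac{\Scal}{2(m+1)}\omega$ solves the equation
\begin{equation}\label{eq:ham}
\nabla_X\phi=\tfrac12(d\trace\phi\wedge JX-d^c\trace\phi\wedge X).
\end{equation}
The metric is then called \emph{weakly Bochner-flat} (WBF), and the
$J$-invariant solutions of~\eqref{eq:ham} are called \emph{hamiltonian
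$2$-forms}. These notions are due to Apostolov, Calderbank and
Gauduchon~\cite{ACG}, whose main theorem describes every WBF metric on a dense
open set. The basic invariant is the \emph{order} $\ell$, which is the number
of non-constant eigenvalues of $\tilde\rho$. Locally it takes every value from
$0$ to $m$. Here we make that theorem global, by deciding which of the local
models extend to complete manifolds.

Some cases were known. Bryant~\cite{bryant} treated complete metrics with
vanishing Bochner tensor: the simply connected ones are symmetric or belong to
an explicit family on $\C^m$. Compact WBF manifolds were classified in real
dimension four in~\cite{ACG0}, and in real dimension six by Apostolov,
Calderbank, Gauduchon and T\o nnesen-Friedman~\cite{ACGT4}, using their
description of compact manifolds with a hamiltonian $2$-form~\cite{ACGT2}.
Only orders $0$ and $1$ appear in these dimensions, and the introduction
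of~\cite{ACGT4} conjectures that this holds in every dimension. On noncompact
manifolds, hamiltonian $2$-forms of higher order have been used to construct
Ricci-flat metrics and solitons~\cite{AC,Cif}, but we know of no
classification of complete WBF metrics beyond Bryant's.

Our argument has three steps. Completeness confines the non-constant
eigenvalues to $\ell$ bounded intervals. Each interval contains a zero of a
polynomial $B$ of degree $\ell+1$, and the one remaining zero allows for at most
one endpoint at infinite distance. Finally, smoothness at the other endpoints
produces a strictly monotone function which has to vanish in every interval of
a chain that stays at finite distance. Such a chain therefore has only one
interval, and this proves the conjecture.

Several tools are borrowed. The use of lengths in the momentum polytope and of
periods of Killing fields follows~\cite{bryant}. The lattice conditions, and
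the proof of smoothness by comparison with a standard metric, are adapted
from~\cite{ACGT2}, which builds on the toric geometry of Delzant, Guillemin and
Abreu. The count of zeros of $B$ is the usual one for Angelesco systems of
multiple orthogonal polynomials. An integration by parts related
to~\eqref{eq:key} below is used in order one in~\cite[\S3.1]{ACGT4}.

Section~\ref{s:local} recalls the local theory and studies the boundary
behaviour of its formulae. Section~\ref{s:range} finds the possible
configurations of intervals and settles the compact case.
Section~\ref{s:class} identifies the base, constructs the complete models and
finishes the classification. Section~\ref{s:ex} contains examples and further
consequences, and an appendix lists the interpolation identities that we use.

The result is stated in terms of the following data. For a polynomial
$\pc(t)=\prod_\eta(t-\eta)^{d_\eta}$ with real roots and any $e\in\R$, we put
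$n_e=d_e+1$, where $d_e=0$ if $e$ is not a root.

\begin{defn}\label{d:datum}
A \emph{datum} $\cD$ of order $\ell\geq1$ and dimension $m=\ell+\deg\pc$
consists of such a polynomial $\pc$, disjoint bounded open intervals
$I_1<\dots<I_\ell$ containing no root of $\pc$, a polynomial $B$ of degree
exactly $\ell+1$ with
\begin{equation}\label{eq:orth}
\int_{I_j}\pc(t)B(t)\,dt=0\qquad(j=1,\dots,\ell),
\end{equation}
and manifolds $S_\eta$, subject to two requirements.

First, the intervals and $B$ are of one of the following types. In each case
$E$ is a set of endpoints, $P(t)=\prod_{e\in E}(t-e)$ and
$\lambda_e=B(e)/(n_eP'(e))$.
\begin{itemize}
\item[(I)] $\ell=1$, $I_1=(c_0,c_1)$, $E=\{c_0,c_1\}$, and
$\lambda_{c_0}=\lambda_{c_1}=-\lambda$ with $\lambda>0$.
\item[(II)] $I_j=(e_j,e_{j+1})$ for $1\leq j\leq\ell$, and
$E=\{e_1,\dots,e_\ell\}$. The polynomial $B$ has positive leading coefficient
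and vanishes at $\gamma:=e_{\ell+1}$.
\item[(III)] $\ell\geq2$, $I_1=(c_0,c_1)$, $I_j=(e_j,e_{j+1})$ for
$2\leq j\leq\ell$, with $c_1<e_2$, and $E=\{c_0,c_1,e_2,\dots,e_\ell\}$. The
polynomial $B$ has positive leading coefficient and vanishes at
$\gamma:=e_{\ell+1}$. Moreover $\lambda_{c_0}=\lambda_{c_1}=-\lambda$ and
$\lambda_{e_j}=k_j\lambda$, with $\lambda>0$ and positive integers $k_j$.
\end{itemize}

Second, for each root $\eta\notin E$ of $\pc$,
$(S_\eta,\eps_\eta g_\eta,\eps_\eta\omega_\eta)$ is a complete simply connected
K\"ahler--Einstein $2d_\eta$-manifold with Ricci form
$-\frac12B(\eta)\omega_\eta$. Here $\eps_\eta=(-1)^i$ if $i$ of the intervals
lie to the right of $\eta$. With $v=E$ in type (II) and $v=E\setminus\{c_0\}$
otherwise, the forms $\kappa_e(\eta)\omega_\eta$ $(e\in v)$ have periods in
$2\pi\Z$, where
\begin{equation}\label{eq:kappa}
\kappa_e(\eta)=-\frac{B(e)}{2n_e}\prod_{e'\in v\setminus\{e\}}
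\frac{\eta-e'}{e-e'}.
\end{equation}
\end{defn}

In types (II) and (III), $B$ exists for every choice of $\pc$ and of the
intervals, and is unique up to a positive factor (Lemma~\ref{l:datum}). No
positivity condition has to be checked.

\begin{result}
Let $m\geq2$.
\begin{enumerate}
\item[(i)] Each datum $\cD$ of order $\ell$ and dimension $m$ defines a
complete simply connected WBF K\"ahler $2m$-manifold $M(\cD)$ of order $\ell$,
given by~\eqref{eq:g}--\eqref{eq:GH} on a dense open set. It is a bundle over
$S=\prod_{\eta\notin E}S_\eta$ whose fibre, in types \textup{(I), (II), (III)}
respectively, is diffeomorphic to
\[
\C P^{n_{c_0}+n_{c_1}-1},\qquad \bigoplus_{j=1}^\ell\C^{n_{e_j}},\qquad
\Bigl(\,\bigoplus_{j=2}^\ell\cO(-k_j)\otimes\C^{n_{e_j}}\to
\C P^{n_{c_0}+n_{c_1}-1}\Bigr).
\]
\item[(ii)] Every complete simply connected WBF K\"ahler $2m$-manifold is
either a product of K\"ahler--Einstein manifolds or holomorphically isometric
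to some $M(\cD)$. The datum is unique up to an affine change of $t$.
\item[(iii)] Every compact connected WBF K\"ahler manifold has order $0$ or
$1$. In the second case its universal cover is of type \textup{(I)}.
\item[(iv)] Type \textup{(II)} occurs in every order $\ell\geq1$, and type
\textup{(III)} in every order $\ell\geq2$.
\end{enumerate}
\end{result}

These statements are Theorems~\ref{t:compact}--\ref{t:class} and
Proposition~\ref{p:exist} below. Examples of type (I) are given
in~\cite{ACG0,ACGT4}. We also show that a complete WBF metric of order $m$ is
Bochner-flat, and that a compact K\"ahler--Einstein manifold with a hamiltonian
$2$-form of order at least two is $\C P^m$. As in the local theory,
K\"ahler--Einstein manifolds are taken as building blocks. Whether a prescribed
bundle arises from a datum is a finite algebraic problem, which we do not solve
in general.

\tableofcontents

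\section{Weakly Bochner-flat metrics in momentum coordinates}\label{s:local}

\subsection{The local theory}

Let $\phi$ be a hamiltonian $2$-form of order $\ell\geq1$ on a connected
K\"ahler $2m$-manifold, $m\geq2$. The characteristic polynomial of the
hermitian endomorphism $-J\circ\phi$ is $\pc(t)q(t)$, where
$\pc(t)=\prod_\eta(t-\eta)^{d_\eta}$ collects the constant roots and
\[
q(t)=\prod_{j=1}^\ell(t-\xi_j)=\sum_{r=0}^\ell(-1)^r\sigma_rt^{\ell-r}.
\]
(This $q$ is written $p_{\mathrm{nc}}$ in~\cite{ACG}.) Put
$\sigma=(\sigma_1,\dots,\sigma_\ell)$, $\Delta_j=q'(\xi_j)$,
$K_r=J\grad\sigma_r$ and $K(t)=J\grad q(t)$. Let $\tor$ be the real span of
$K_1,\dots,K_\ell$. We use the main theorem of~\cite{ACG}, with its
refinements in \S\S5.3--5.4 there, in the following form; see
also~\cite[Theorem~1]{ACGT2}.

\begin{local}
The $K_r$ are commuting Killing fields preserving $\phi$. The set $M^0$ where
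they are independent is open, dense and connected. On $M^0$ the roots
$\xi_1<\dots<\xi_\ell$ are smooth, and locally
\begin{equation}\label{eq:g}\begin{gathered}
g=\sum_\eta q(\eta)g_\eta+G+H(\theta,\theta),\qquad
\omega=\sum_\eta q(\eta)\omega_\eta+\sum_r d\sigma_r\wedge\theta_r,\\
d\theta=\sum_\eta\omega_\eta\otimes K(\eta).
\end{gathered}\end{equation}
Here $\theta=\sum_r\theta_rK_r$ is a $\tor$-valued connection form, and the
$(g_\eta,\omega_\eta)$ are positive or negative definite K\"ahler metrics of
dimension $2d_\eta$. They live on the factors of the local K\"ahler quotient,
which correspond to the $\eta$-eigenspaces. For some functions $\Theta_j$ of
one variable,
\begin{equation}\label{eq:GH}
G=\sum_j\frac{\Delta_j\,d\xi_j^2}{\Theta_j(\xi_j)},\qquad
H(K(s),K(t))=q(s)q(t)\sum_j
\frac{\Theta_j(\xi_j)}{\Delta_j(\xi_j-s)(\xi_j-t)}.
\end{equation}
Conversely, whenever $g$ is positive definite, these formulae define a K\"ahler
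metric with a hamiltonian $2$-form of order $\ell$.

The metric is WBF, with $\tilde\rho$ a constant linear combination of $\phi$
and $\omega$, if and only if there is a polynomial
$B(t)=bt^{\ell+1}+b_0t^\ell+\cdots$ such that the functions $F_j=\pc\Theta_j$
and the Ricci forms $\rho_\eta$ of the $g_\eta$ satisfy
\begin{equation}\label{eq:wbf}
F_j'=\pc B,\qquad\rho_\eta=-\tfrac12B(\eta)\omega_\eta.
\end{equation}
In this case $\rho=-\frac12(b(\phi+\sigma_1\omega)+b_0\omega)$. The metric is
Bochner-flat if and only if, in addition, the $F_j$ all coincide and vanish at
the roots of $\pc$, and each $g_\eta$ has constant holomorphic sectional
curvature.
\end{local}

We record three consequences. First, $\tilde\rho+\frac12b\phi$ is a constant
multiple of $\omega$, so $g$ has order $\ell$ exactly when $b\neq0$. Second,
the Vandermonde determinant gives
\begin{equation}\label{eq:det}
\det\bigl(g(K_r,K_s)\bigr)=\prod\nolimits_j|\Theta_j(\xi_j)|.
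\end{equation}
Third, if $F_j(e)=0$, then $\Theta_j(t)=\pc(t)^{-1}\int_e^t\pc B$ is regular at
$e$, with
\begin{equation}\label{eq:end}
\Theta_j(e)=0,\qquad\Theta_j'(e)=B(e)/n_e,
\end{equation}
and it has the sign of $(t-e)B(t)$ for $t$ near $e$. In particular each root of
$\pc$ is a zero or a pole of the rational function $\Theta_j$.

\subsection{Profiles}

\begin{defn}
A \emph{profile} consists of $\pc$, a polynomial $B$ of degree at most
$\ell+1$, primitives $F_j$ of $\pc B$, and bounded intervals
$I_j=(\alpha_j,\beta_j)$ with $\beta_j\leq\alpha_{j+1}$. We require that
$\Theta_j=F_j/\pc$ vanish at $\alpha_j$ and $\beta_j$, and that
$(-1)^{\ell-j}\Theta_j$ be finite and positive on $I_j$.
\end{defn}

\begin{lemma}\label{l:zeros}
In a profile, $B$ changes sign in each $I_j$. It vanishes at no more than one
endpoint, which can only be $\alpha_1$ or $\beta_\ell$, and such a zero is
simple. If $B(\beta_\ell)=0$, then $b>0$.
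\end{lemma}
\begin{proof}
By the sign rule after~\eqref{eq:end}, $B$ has sign $(-1)^{\ell-j}$ just to the
right of $\alpha_j$, and the opposite sign just to the left of $\beta_j$. This
accounts for $\ell$ zeros, so there is at most one more, counted with
multiplicity. Since $B$ has the same sign just to the left of $\beta_j$ and
just to the right of $\alpha_{j+1}$, the number of zeros in
$[\beta_j,\alpha_{j+1}]$ is even, hence zero. If $B(\beta_\ell)=0$, then
$\beta_\ell$ is the largest zero and $B<0$ just to its left.
\end{proof}

\begin{lemma}\label{l:datum}
Every datum defines a profile, with $F_j(t)=\int_{\alpha_j}^t\pc B$, and $E$ is
the set of endpoints where $B\neq0$. For any $\pc$ and any intervals as in type
\textup{(II)} or \textup{(III)}, there is exactly one monic $B$ of degree
$\ell+1$ satisfying~\eqref{eq:orth} and $B(\gamma)=0$.
\end{lemma}
\begin{proof}
Equation~\eqref{eq:orth} and $B(\gamma)=0$ are $\ell+1$ linear conditions on
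the polynomials of degree at most $\ell+1$, so they have a nonzero solution.
Any such solution vanishes at $\gamma$ and at a point $x_j$ of each $I_j$. It
therefore has degree $\ell+1$ and no other zeros, and it is unique up to scale.
In type (I), $B(c_0)>0>B(c_1)$, so $B$ again has just one zero in $I_1$.

In all cases $F_j$ vanishes at both ends of $I_j$ and has a single critical
point in $I_j$. Hence $\Theta_j$ has no zero in $I_j$, and its sign there is
that of $B(\alpha_j)$, namely $(-1)^{\ell-j}$.
\end{proof}

Replacing $\phi$ by $-\phi$ reflects the $t$-axis, so we shall always assume
$B(\alpha_1)\neq0$. If $B(\beta_\ell)=0$, we call $\gamma=\beta_\ell$ the
\emph{cusp}. Conditions involving $\gamma$ are to be omitted when there is no
cusp. Let $E$ be the set of all other endpoints.

The connected components of $\bigcup_j\overline{I_j}$ will be called
\emph{blocks}, and a block is \emph{closed} if it does not contain $\gamma$.
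If two intervals share an endpoint, then the two polynomials $F_j$ have the same
derivative and a common zero, so they coincide. The $\Theta_j$ thus define one
function $\Theta$, analytic near the union of the blocks. Its zeros on the
blocks are simple zeros at the points of $E$ and a double zero at $\gamma$.

\subsection{The momentum polytope}

For $e\in E$ define an affine function of $\sigma\in\R^\ell$, and the
corresponding element of $\tor$, by
\[
\mu_e=-2q(e)/\Theta'(e),\qquad X_e=-2K(e)/\Theta'(e).
\]
A monic $q$ of degree $\ell$ has a root in each $I_j$ if and only if it has the
appropriate signs at all the endpoints. The set of such $q$ is therefore
\[
\Pi^0=\{\sigma:\mu_e>0\text{ for all }e\in E,\ q(\gamma)>0\}.
\]
It is bounded and convex. We let $\Pi$ be the set defined by $\mu_e\geq0$ and
$q(\gamma)>0$. For $\sigma\in\Pi$ the roots of $q$ lie in the blocks and differ
from $\gamma$.

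\begin{lemma}\label{l:bdry}
There are smooth functions $h_{ee'}$ on $\overline\Pi$, a smooth symmetric
tensor $G_1$ on $\Pi$ and a constant $C$ such that on $\Pi^0$, for
$e,e'\in E$,
\begin{gather}
H(X_e,X_{e'})=2\delta_{ee'}\mu_e+h_{ee'}\mu_e\mu_{e'},\label{eq:H}\\
G=\sum_{e\in E}\frac{d\mu_e^2}{2\mu_e}+G_1,\label{eq:G}\\
H(K(\gamma),K(\gamma))\leq C\,q(\gamma)^2.\label{eq:cusp}
\end{gather}
\end{lemma}
\begin{proof}
Write $u[q]=\sum_ju(\xi_j)/\Delta_j$. This is smooth in $\sigma$ wherever $u$
is analytic near the roots of $q$, even if these collide, and
$(t-e)^{-1}[q]=-1/q(e)$ (see the appendix).

By~\eqref{eq:GH}, $H(X_e,X_{e'})=\mu_e\mu_{e'}\,u[q]$ with
$u=\Theta(t)/((t-e)(t-e'))$. If $e\neq e'$, then $u$ is analytic near the
blocks. If $e=e'$, then it differs from such a function by $\Theta'(e)/(t-e)$,
which contributes $2/\mu_e$ to $u[q]$. This proves~\eqref{eq:H}.
Inequality~\eqref{eq:cusp} follows in the same way, because
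$\Theta(t)/(t-\gamma)^2$ is analytic near the blocks and $\overline\Pi$ is
compact.

The $1$-form $dq(t)=\sum_r(-1)^rt^{\ell-r}d\sigma_r$ equals $-\Delta_jd\xi_j$
at $t=\xi_j$. Hence $G=u[q]$ with $u=dq(t)^2/\Theta(t)$. On the blocks, away
from $\gamma$, the only singularities of $u$ are simple poles at the points
$e\in E$, with principal parts $dq(e)^2/(\Theta'(e)(t-e))$. Each contributes
$-dq(e)^2/(\Theta'(e)q(e))=d\mu_e^2/(2\mu_e)$.
\end{proof}

\section{The eigenvalues on a complete manifold}\label{s:range}

In this section $M$ is a complete connected WBF manifold of order $\ell\geq1$,
and $\phi=\pm\tilde\rho$, so that $b\neq0$.

\subsection{The range of the roots}

The polynomials $F_j$ and $B$ are determined on any open subset of $M^0$ by
$\Theta_j(\xi_j)=\Delta_j|d\xi_j|^2$. As $M^0$ is connected, they are globally
defined. By a \emph{lift} of a path in the variables $\xi_j$ we mean a curve in
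$M^0$ over that path which is tangent to the span of the $\grad\xi_j$. Its
length is computed by $G$.

\begin{prop}\label{p:range}
The intervals $I_j=\xi_j(M^0)$ and the polynomials $\pc,B,F_j$ form a profile.
Every smooth path in $\prod_jI_j\cong\Pi^0$ has a unique lift from any point
over its initial point.
\end{prop}
\begin{proof}
The function $\Theta_j$ is finite and has the sign $(-1)^{\ell-j}$ of
$\Delta_j$ on the interval $\xi_j(M^0)$. Let $\hat I_j\supseteq\xi_j(M^0)$ be
the largest open interval on which $\Theta_j$ has no zero or pole. Consider a
smooth path $[0,1]\to\prod_j\hat I_j$ starting at $\xi(x)$, with $x\in M^0$. A
lift defined on $[0,s_0)$ has bounded speed, so it has a limit in $M$.
By~\eqref{eq:det} this limit lies in $M^0$. The lift therefore exists on
$[0,1]$. It follows that $\xi(M^0)=\prod_j\hat I_j$. So $I_j=\hat I_j$, and
these intervals are disjoint because the roots are distinct on $M^0$.

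Now let $\xi_j$ tend to an end of $I_j$ along a lift on which the other roots
are fixed. The length element is $|\Delta_j/\Theta_j|^{1/2}d\xi_j$. If the end
is a pole of $\Theta_j$, the length is finite. If the end is infinite, then
$\Theta_j$ has degree $\ell+2$ and $\Delta_j$ has degree $\ell-1$ in $\xi_j$,
so the length is again finite. In both cases the lift converges in $M$ while
the determinant~\eqref{eq:det} tends to infinity, which is impossible. Hence
both ends are zeros of $\Theta_j$.
\end{proof}

By continuity, $\mu_e\geq0$ on $M$, and~\eqref{eq:H} and~\eqref{eq:cusp} hold
on $M$ with $g$ in place of $H$.

\subsection{The lattice}

A \emph{vertex} is a set $v=\{v_1<\dots<v_\ell\}\subseteq E$ in which $v_j$ is
an endpoint of $I_j$. Thus the vertices are the sets obtained from $E$ by
deleting one point from each closed block. Since $M$ is complete, so are the
Killing fields in $\tor$. Let
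$\Gamma=\{X\in\tor:\exp(2\pi X)=\mathrm{id}_M\}$.

\begin{prop}\label{p:lattice}
For every vertex $v$, the fields $X_e$ $(e\in v)$ form a $\Z$-basis of
$\Gamma$. The torus $\T=\tor/2\pi\Gamma$ acts freely on $M^0$.
\end{prop}
\begin{proof}
Let $x\in M^0$. The segment from $\xi(x)$ to $(v_1,\dots,v_\ell)$ has finite
length, because the zeros of $\Theta$ on $E$ are simple. Its lift from $x$
therefore converges to a point $y\in M$. For $e\in v$ the nonnegative function
$\mu_e$ vanishes at $y$. Hence $X_e(y)=0$ and $\nabla X_e=JQ_e$ at $y$, where
$Q_e$ is the hessian of $\mu_e$. This endomorphism is hermitian and nonzero,
since $X_e$ is a nonzero holomorphic Killing field. The quadratic terms
of~\eqref{eq:H} at $y$ give
\[
g(Q_ew,Q_{e'}w)=\delta_{ee'}\,g(Q_ew,w)\qquad(w\in T_yM,\ e,e'\in v).
\]
So the $Q_e$ are the orthogonal projections onto mutually orthogonal nonzero
complex subspaces.

The $X_e$ $(e\in v)$ form a basis of $\tor$. The isometry
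$\tau=\exp(2\pi\sum_ea_eX_e)$ fixes $y$. Its differential there is
multiplication by $\exp(2\pi ia_e)$ on the image of $Q_e$, and is the identity
on the orthogonal complement of these images. Thus $\tau=\mathrm{id}$ if and
only if all $a_e$ are integers.

If $\tau$ fixes $x$, it fixes the whole lift, and so it fixes a point
$\exp_yw\in M^0$ with $w$ arbitrarily small. No $Q_ew$ is zero, as otherwise
$X_e$ would vanish at that point. Since $d\tau_y(w)=w$, all $a_e$ are integers.
\end{proof}

\subsection{The three configurations}

Let $E'\subseteq E$ have $\ell+1$ elements and let $P$ be the monic polynomial
with these roots. By~\eqref{eq:lag1},
\begin{equation}\label{eq:rel}
\sum_{e\in E'}\lambda_e\mu_e=-2,\qquad\sum_{e\in E'}\lambda_eX_e=0,
\qquad\text{where }\lambda_e=\frac{\Theta'(e)}{P'(e)}.
\end{equation}
If $E'\setminus\{c\}$ is a vertex, Proposition~\ref{p:lattice} and the second
relation, applied to $X_c\in\Gamma$, show that
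\begin{equation}\label{eq:int}
\lambda_e/\lambda_c\in\Z\qquad\text{for all }e\in E'.
\end{equation}
Here $X_c\in\Gamma$ because every point of $E$ belongs to some vertex.

\begin{prop}\label{p:types}
The intervals $I_j$ and the polynomial $B$ satisfy~\eqref{eq:orth} and are of
type \textup{(I), (II)} or \textup{(III)}.
\end{prop}
\begin{proof}
Equation~\eqref{eq:orth} holds because $F_j$ vanishes at both ends of $I_j$.

Suppose that there are two closed blocks. Choose distinct points $c_0,c_1\in E$
in the first and $c_0',c_1'\in E$ in the second. For $i=0,1$, form $E_i$ by
deleting $c_i'$ from $E$, together with one point (the same for both $i$) from
each further closed block. Both $E_i\setminus\{c_0\}$ and $E_i\setminus\{c_1\}$
are vertices. By~\eqref{eq:int}, the coefficients in~\eqref{eq:rel} for $E_i$
satisfy $|\lambda^{(i)}_{c_0}|=|\lambda^{(i)}_{c_1}|$. But
\[
\lambda^{(0)}_c/\lambda^{(1)}_c=(c-c_0')/(c-c_1')\qquad(c=c_0,c_1),
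\]
and the right hand side is a positive injective function of $c$ on the first
block. This is a contradiction.

If there is no closed block, we are in type (II), by Lemma~\ref{l:zeros}.
Otherwise there is exactly one. It is made of $I_1,\dots,I_{\ell_0}$ for some
$\ell_0\geq1$, with endpoints $c_0<\dots<c_{\ell_0}$. For $j>\ell_0$, let $e_j$
be the left endpoint of $I_j$. The set $E$ consists of the $c_i$ and the $e_j$,
so we may take $E'=E$ in~\eqref{eq:rel}. The signs of $\Theta'(c_i)$ and
$P'(c_i)$ are $(-1)^{\ell-i-1}$ and $(-1)^{\ell-i}$, while $\Theta'(e_j)$ and
$P'(e_j)$ both have sign $(-1)^{\ell-j}$. Since every $E\setminus\{c_i\}$ is a
vertex, \eqref{eq:int} gives
\[
\lambda_{c_i}=-\lambda,\qquad\lambda_{e_j}=k_j\lambda,
\]
with $\lambda>0$ and positive integers $k_j$.

It remains to show that $\ell_0=1$. Put $W=\pc P$. By~\eqref{eq:end} and
partial fractions,
\begin{equation}\label{eq:pf}
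\frac BP=b+\sum_{e\in E}\frac{n_e\lambda_e}{t-e},\qquad
\frac{W'}W=\sum_{e\in E}\frac{n_e}{t-e}+\sum_{\eta\notin E}\frac{d_\eta}{t-\eta}.
\end{equation}
Now $F_1'=W\cdot B/P$, and the poles at the $c_i$ cancel in
$B/P+\lambda W'/W$. Thus
\begin{equation}\label{eq:key}
(F_1+\lambda W)'=Wf,\qquad
f(t)=b+\lambda\sum_{j>\ell_0}\frac{(k_j+1)n_{e_j}}{t-e_j}
+\lambda\sum_{\eta\notin E}\frac{d_\eta}{t-\eta}.
\end{equation}
Both $F_1$ and $W$ vanish at $c_0,\dots,c_{\ell_0}$, and $W$ has no zero in the
$I_j$. By Rolle's theorem, $f$ vanishes in each of $I_1,\dots,I_{\ell_0}$. On
the other hand, $f$ has no pole in $[c_0,c_{\ell_0}]$, and all its residues are
positive. So either $f$ is strictly decreasing on this interval, or it is the
nonzero constant $b$. Hence $\ell_0=1$. We are in type (I) if $\ell=1$, and in
type (III) otherwise.
\end{proof}

\begin{thm}\label{t:compact}
A compact connected WBF K\"ahler manifold has order at most one. If the order
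is one, its profile is of type \textup{(I)}.
\end{thm}
\begin{proof}
Suppose that $\ell\geq1$ and that there is a cusp. By~\eqref{eq:cusp},
$|dq(\gamma)|^2\leq Cq(\gamma)^2$ on $M$, so $q(\gamma)$ vanishes nowhere. But
its infimum on $M^0$ is zero, which contradicts compactness. Hence the profile
is of type (I).
\end{proof}

\section{Classification of complete weakly Bochner-flat metrics}\label{s:class}

\subsection{The base}

We keep the hypotheses of section~\ref{s:range}. A level set $Z$ of $\sigma$
over a point of $\Pi^0$ is closed in $M$, and by~\eqref{eq:det} it lies in
$M^0$. Lifting segments gives a $\T$-equivariant diffeomorphism
$M^0\cong Z\times\Pi^0$. So $Z$ is connected, and $Z/\T$ is a complete K\"ahler
manifold with metric $\sum_\eta q(\eta)g_\eta$. The eigenspaces of $\phi$ induce
parallel distributions on it. By the de~Rham theorem, its universal cover is a
product of complete simply connected manifolds $(S_\eta,\eps_\eta g_\eta)$, one
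for each root of $\pc$.

\begin{prop}\label{p:base}
The $S_\eta$ with $\eta\notin E$ satisfy the conditions of
Definition~\textup{\ref{d:datum}}. If $e\in E$ is a root of $\pc$, then
$\hat g_e:=-\frac14\Theta'(e)g_e$ is the Fubini--Study metric of holomorphic
sectional curvature $4$ on $S_e\cong\C P^{d_e}$.
\end{prop}
\begin{proof}
The Einstein condition is~\eqref{eq:wbf}. The principal $\T$-bundle $Z\to Z/\T$
pulls back to a bundle on $S_\eta$ with curvature $\omega_\eta\otimes K(\eta)$.
By~\eqref{eq:lag2} and~\eqref{eq:end},
\begin{equation}\label{eq:Keta}
K(\eta)=\sum_{e\in v}\kappa_e(\eta)X_e,
\end{equation}
and the $X_e$ $(e\in v)$ form a basis of $\Gamma$. This gives the condition on
periods.

Let $e\in E$ be a root of $\pc$. Then $q(e)g_e=2\mu_e\hat g_e$, so $\hat g_e$ is
positive definite. Let $X$ be a unit vector in the $e$-eigenspace at a point of
$M^0$. By~\eqref{eq:g}, the second fundamental form of the level set of
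$\sigma$ is $-\frac12g\otimes\grad\log\mu_e$ on this eigenspace, and
$d\theta(X,JX)=J\grad\log\mu_e$. The Gauss equation and O'Neill's
formula~\cite{ONeill} now relate the holomorphic sectional curvatures:
\[
\Hol_g(X)=\frac{\Hol_{\hat g_e}(X)}{2\mu_e}
-\bigl(\tfrac14+\tfrac34\bigr)|d\log\mu_e|^2
=\frac{\Hol_{\hat g_e}(X)-4}{2\mu_e}-h_{ee}.
\]
The last equality is~\eqref{eq:H}. Keep the point of $Z$ and the direction of
$X$ fixed, and let $\sigma$ tend along a segment to a vertex containing $e$.
The corresponding curve converges in $M$, so the left hand side stays bounded,
while $\mu_e\to0$. Hence $\Hol_{\hat g_e}=4$.
\end{proof}

Together with Proposition~\ref{p:types}, this attaches a datum to $M$.

\subsection{The complete models}

\begin{thm}\label{t:model}
For every datum $\cD$ of dimension $m\geq2$ there is a complete simply
connected WBF manifold $M(\cD)$ as described in part \textup{(i)} of the
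theorem in the introduction.
\end{thm}
\begin{proof}
Lemma~\ref{l:datum} provides a profile. Let $\tor$ be the vector space with
basis $K_1,\dots,K_\ell$, and define $K(t)$, $X_e$, $\mu_e$ and $\Pi$ as before.
The identities~\eqref{eq:rel} and~\eqref{eq:Keta} are algebraic, so they remain
valid.

\smallskip\noindent\emph{The manifold.}
Since the $S_\eta$ are simply connected, $H_2(S,\Z)=\bigoplus H_2(S_\eta,\Z)$.
For each $e\in v$ there is therefore a hermitian line bundle $L_e\to S$ with a
connection $D$ whose connection form, on the unit circle bundle, has exterior
derivative $\sum_{\eta\notin E}\kappa_e(\eta)\omega_\eta$. In types (I) and
(III), let $L_{c_0}$ be trivial and put $\kappa_{c_0}=0$. Let
$V=\bigoplus_{e\in E}L_e\otimes\C^{n_e}$, with fibre coordinates $z_e$, and set
\[
Y=\{z\in V:\text{for some }\sigma\in\Pi,\
\tfrac12|z_e|^2=\mu_e(\sigma)\text{ for all }e\in E\}.
\]
The point $\sigma$ is an affine function of the $|z_e|^2$, so it is smooth on
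$Y$.

In type (II) the $\mu_e$ are affine coordinates on $\R^\ell$ and $\Pi$ is
bounded. So $Y$ is a bundle of open ellipsoids, and we put $M(\cD)=Y$. In types
(I) and (III), $Y$ is, by~\eqref{eq:rel}, the open subset $q(\gamma)>0$ of the
hypersurface
\[
|z_{c_0}|^2+|z_{c_1}|^2-\sum\nolimits_{j\geq2}k_j|z_{e_j}|^2=4/\lambda.
\]
The circle with weights $(1,1,-k_2,\dots,-k_\ell)$ acts freely on $Y$, and we
put $M(\cD)=Y/S^1$. In type (I) the fibre over $S$ is a projective space. In
type (III) it is the subset $q(\gamma)>0$ of
$\bigoplus_j\cO(-k_j)\otimes\C^{n_{e_j}}$. The function $q(\gamma)$ is positive
on the zero section. Along each ray it is affine in the squared radius, and it
is eventually negative because $\Pi$ is bounded. So this subset is an open disc
bundle. In every case the fibre is as stated, and $M(\cD)$ is simply connected.

\smallskip\noindent\emph{The metric.}
Let $(\hat g_e,\hat\omega_e)$ be the Fubini--Study metric of holomorphic
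sectional curvature $4$ on $\C P^{d_e}$. Let $\vartheta_e$ be the connection form
for scalar multiplication on $z_e\neq0$. Then $\mu_e\vartheta_e$ is smooth on
$Y$, and
\begin{equation}\label{eq:flat}
|Dz_e|^2=2\mu_e\hat g_e+\frac{d\mu_e^2}{2\mu_e}+2\mu_e\vartheta_e^2,\qquad
d\vartheta_e=2\hat\omega_e+\sum_{\eta\notin E}\kappa_e(\eta)\omega_\eta.
\end{equation}
Put $g_e=-4\hat g_e/\Theta'(e)$, $\omega_e=-4\hat\omega_e/\Theta'(e)$ and
$\theta=\sum_{e\in E}\vartheta_eX_e$. By~\eqref{eq:rel}, $\theta$ descends to
the dense open set $\sigma^{-1}(\Pi^0)$ of $M(\cD)$. By~\eqref{eq:Keta}
and~\eqref{eq:flat}, $d\theta=\sum_\eta\omega_\eta\otimes K(\eta)$, the sum
being over all roots of $\pc$. The Ricci form of $g_e$ is
$2n_e\hat\omega_e=-\frac12B(e)\omega_e$. Thus~\eqref{eq:g} defines a positive
definite WBF K\"ahler metric of order $\ell$ on $\sigma^{-1}(\Pi^0)$.

By~\eqref{eq:H}, \eqref{eq:G} and~\eqref{eq:flat}, its pullback to $Y$ is
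\begin{align*}
g&=\sum_{\eta\notin E}q(\eta)g_\eta+\sum_{e\in E}|Dz_e|^2+G_1
+\sum_{e,e'\in E}h_{ee'}(\mu_e\vartheta_e)(\mu_{e'}\vartheta_{e'}),\\
\omega&=\sum_{\eta\notin E}q(\eta)\omega_\eta
+\sum_{e\in E}(2\mu_e\hat\omega_e+d\mu_e\wedge\vartheta_e).
\end{align*}
The last sum is the standard K\"ahler form of the fibres of $V$, evaluated on
$Dz$. Both tensors therefore extend smoothly to $Y$. By continuity they descend
to $M(\cD)$. There $\omega$ is nondegenerate. Indeed, its horizontal part is
nondegenerate because $q(\eta)\neq0$ on $\Pi$ for $\eta\notin E$, and its
vertical part is the standard symplectic form or its symplectic reduction.
Hence the endomorphism $J$ with $g=\omega(\cdot,J\cdot)$ is smooth, and $J^2=-1$
by continuity. It follows that $g$ is nondegenerate, and so positive definite.
The K\"ahler and WBF equations hold everywhere by continuity.

\smallskip\noindent\emph{Completeness.}
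By~\eqref{eq:cusp}, $\log q(\gamma)$ has bounded gradient. A curve of finite
length therefore stays in a set $\{q(\gamma)\geq\delta\}$ with $\delta>0$. On
this set $\sigma$ takes values in a compact subset of $\Pi$. Hence its
projection to $S$ is proper, and $g\geq\sum_{\eta\notin E}q(\eta)g_\eta$
dominates a positive multiple of the complete metric $\sum\eps_\eta g_\eta$. So
the curve stays in a compact set.
\end{proof}

\subsection{End of the classification}

\begin{thm}\label{t:class}
A complete simply connected WBF K\"ahler manifold $M$ is a product of
K\"ahler--Einstein manifolds, or is holomorphically isometric to $M(\cD)$ for a
datum $\cD$, which is unique up to an affine change of $t$.
\end{thm}
\begin{proof}
If the order is zero, then $\tilde\rho$ is parallel by~\eqref{eq:ham}. So the
Ricci tensor is parallel, and the de~Rham theorem applies.

Otherwise let $\cD$ be the datum given by Propositions~\ref{p:types}
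and~\ref{p:base}. On suitable open sets, $M$ and $M(\cD)$ are both given
by~\eqref{eq:g}, with the same $\Theta_j$ and the same $g_\eta$. Their
connection forms have the same curvature, so they are locally gauge equivalent.
Thus an open subset of $M$ is holomorphically isometric to an open subset of
$M(\cD)$.

Both metrics are real analytic. To see this, recall that $\Scal$ is a Killing
potential, so that $U=\grad^{1,0}\Scal$ is holomorphic. If $u$ is a suitably
normalized local K\"ahler potential, then $\Scal-U(u)$ is a holomorphic
function. The real part of this relation is an analytic elliptic equation of
order four for $u$, and so $u$ is analytic~\cite{morrey}. An isometry between
connected open subsets of complete simply connected analytic riemannian
manifolds extends to a global isometry~\cite[Chapter~VI, Corollary~6.4]{KN}. The
extension is holomorphic because $J$ is parallel.

Finally, the metric of $M(\cD)$ determines $\phi$ up to
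$\phi\mapsto a\phi+a'\omega$ with $a\neq0$, since $b\neq0$. From $\phi$ one
recovers $\pc$, the $I_j$, $B$ and the $S_\eta$ as in
Propositions~\ref{p:range} and~\ref{p:base}. The ambiguity in $\phi$ is the
change $t\mapsto at+a'$, with the induced rescaling of $B$ and of the $g_\eta$.
\end{proof}

\begin{rem}
Since $\Pi$ is bounded, every complete WBF metric has bounded Ricci curvature.
In types (II) and (III), $B(\eta)q(\eta)$ has the sign of $\eta-\gamma$. So the
Einstein constant of $\eps_\eta g_\eta$ is positive, zero or negative according
as $\eta<\gamma$, $\eta=\gamma$ or $\eta>\gamma$.
\end{rem}

\section{Examples and consequences}\label{s:ex}

\subsection{Noncompact examples of every order}

\begin{prop}\label{p:exist}
For $1\leq\ell\leq m-1$ there are complete WBF metrics of type \textup{(II)}
and order $\ell$ on $\R^{2m}$ which are not Bochner-flat. For every $\ell\geq2$
there are data of type \textup{(III)} and order $\ell$.
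\end{prop}
\begin{proof}
For type (II), choose any $e_1<\dots<e_\ell<\gamma<\eta$. Let
$\pc=(t-\eta)^{m-\ell}$ and take $B$ from Lemma~\ref{l:datum}. Since
$B(\eta)>0$, we may take $S_\eta$ to be a complex hyperbolic space, and the
condition on periods is empty. As $F_\ell(\gamma)=0$ and $F_\ell'\neq0$ on
$(\gamma,\eta)$, we have $F_\ell(\eta)\neq0$. So the metric is not Bochner-flat.

For type (III), take $c_0=-1$, $c_1=1$ and $\pc=(t^2-1)^{n-1}$ with $n$ large,
so that $S$ is a point. We treat $1<e_2<\dots<e_\ell<e_{\ell+1}=\gamma$ as
parameters. The polynomial $B=(t-\gamma)\prod_j(t-x_j)$ of Lemma~\ref{l:datum}
depends continuously on them. By~\eqref{eq:orth}, $x_j$ is the mean of $t$ on
$I_j$ for the weight
\[
|t^2-1|^{n-1}\,|t-\gamma|\prod\nolimits_{i\neq j}|t-x_i|.
\]
The factor following $|t^2-1|^{n-1}$ is bounded above, and its integral over
any subinterval of given length is bounded below, uniformly in $n$. The weight
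therefore concentrates where $|t^2-1|$ is largest. So $x_1\to0$ and
$x_j\to e_{j+1}$ for $j\geq2$ as $n\to\infty$. For $2\leq j\leq\ell-1$ that
factor then has a nonzero limit near $e_{j+1}$, and Laplace's method gives
\[
n(e_{j+1}-x_j)\to(e_{j+1}^2-1)/(2e_{j+1}).
\]
These limits are locally uniform in the parameters. Since $n_e\lambda_e$ is the
residue of $B/P$ at $e$, we obtain, for $3\leq j\leq\ell$,
\[
n\lambda_{\pm1}\to-\frac{(\gamma\mp1)^2}{2(e_2\mp1)},\qquad
\lambda_{e_2}\to\frac{e_2(\gamma-e_2)^2}{e_2^2-1},\qquad
n\lambda_{e_j}\to\frac{(\gamma-e_j)^2}{2(e_j-e_2)}.
\]
Hence the continuous maps
\[
\Phi^n=\Bigl(\frac{\lambda_{-1}}{\lambda_1},-\frac{\lambda_{e_2}}{n\lambda_1},
-\frac{\lambda_{e_3}}{\lambda_1},\dots,-\frac{\lambda_{e_\ell}}{\lambda_1}\Bigr)
\]
converge locally uniformly to the map $\Phi$ with components
\begin{gather*}
\Phi_1=\frac{(\gamma+1)^2(e_2-1)}{(\gamma-1)^2(e_2+1)},\qquad
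\Phi_2=\frac{2e_2(\gamma-e_2)^2}{(e_2+1)(\gamma-1)^2},\\
\Phi_j=\frac{(e_2-1)(\gamma-e_j)^2}{(\gamma-1)^2(e_j-e_2)}\qquad(j\geq3).
\end{gather*}
We have $\partial\Phi_1/\partial e_2>0$. On the curve $\Phi_1=1$, which is
$e_2=\frac12(\gamma+\gamma^{-1})$, we have $\Phi_2=\frac12(1+\gamma^{-2})$. So
$(\Phi_1,\Phi_2)$ is a local diffeomorphism at $(e_2,\gamma)=(\frac54,2)$, where
its value is $(1,\frac58)$. For $j\geq3$, $\Phi_j$ decreases from $\infty$ to
$0$, with nonzero derivative, as $e_j$ runs over $(e_2,\gamma)$. We may thus
choose $e_3<\dots<e_\ell$ with $\Phi_j=\ell+1-j$.

At the resulting point the derivative of $\Phi$ is block triangular and
invertible. By the homotopy invariance of the Brouwer degree, $\Phi^n$ takes the
same value nearby for all large $n$. If $8$ divides $n$, this is a datum of type
(III), with $k_2=5n/8$ and $k_j=\ell+1-j$ for $j\geq3$.
\end{proof}

\subsection{Metrics of maximal order}

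\begin{prop}
In type \textup{(III)}, $\sum_jk_jn_{e_j}<n_{c_0}+n_{c_1}$. A complete WBF
K\"ahler $2m$-manifold of order $m$ is Bochner-flat, and so is covered by one of
Bryant's metrics on $\C^m$.
\end{prop}
\begin{proof}
In type (III) the zeros of $B$ are $x_1<\dots<x_\ell<\gamma$, and each exceeds
the corresponding member of $c_0<c_1<e_2<\dots<e_\ell$. As $b>0$, the
coefficient of $1/t$ in the expansion of $B/P$ at infinity is negative.
By~\eqref{eq:pf} this coefficient is
$\lambda(\sum_jk_jn_{e_j}-n_{c_0}-n_{c_1})$.

If $\ell=m\geq2$, then $\pc=1$ and type (I) is excluded. In type (II) the $F_j$
coincide, so the metric is Bochner-flat. In type (III) the inequality forces
$\ell=2$ and $k_2=1$. Normalize $I_1=(-1,1)$ and write $e=e_2>1$.
Then~\eqref{eq:key} reads $(F_1+\lambda W)'=(t^2-1)(b(t-e)+2\lambda)$.
Integrating over $I_1$ gives $2\lambda=be$, so that
$F_1+\lambda W=\frac14b(t^2-1)^2$. Therefore
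\[
F_2=F_1-F_1(e)=\tfrac14b\,(t-e)\bigl((t+e)(t^2+e^2-2)-2e(t^2-1)\bigr).
\]
This is positive for all $t>e$, which contradicts $F_2(\gamma)=0$.
\end{proof}

\subsection{Compact K\"ahler--Einstein manifolds}

\begin{prop}
A compact connected K\"ahler--Einstein $2m$-manifold with a hamiltonian
$2$-form of order $\ell\geq2$ is $\C P^m$ with a Fubini--Study metric.
\end{prop}
\begin{proof}
The local classification applies with $b=0$. In section~\ref{s:range} and
Proposition~\ref{p:base}, the hypothesis $b\neq0$ was used twice: to show that
the intervals are bounded, which now follows from compactness, and in the last
step of Proposition~\ref{p:types}. By Lemma~\ref{l:zeros} there is no cusp, so
there is a single closed block, with $\ell_0=\ell\geq2$.

The function $f$ in~\eqref{eq:key} has two zeros on this block, so it vanishes
identically. Hence all roots of $\pc$ lie in $E$, and $F_j=-\lambda\pc P$ for
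all $j$. By Proposition~\ref{p:base}, each $g_\eta$ has constant holomorphic
sectional curvature. So $g$ is Bochner-flat as well as Einstein, and
$\rho=\frac12(m+1)\lambda\omega$ is positive. Thus $g$ has constant positive
holomorphic sectional curvature.
\end{proof}

\appendix
\section{Interpolation identities}

Let $q$ be monic of degree $\ell$ with simple roots $\xi_j$, and let $u$ be
analytic near these roots. By the residue theorem,
\[
u[q]=\sum_{j=1}^\ell\frac{u(\xi_j)}{q'(\xi_j)}
=\frac1{2\pi i}\oint\frac{u(t)}{q(t)}\,dt,
\]
where the contour is a union of small circles around the roots. The integral
also makes sense when roots are repeated, and it is analytic in the
coefficients of $q$. The partial fraction expansion of $1/q$, evaluated at $e$,
gives $(t-e)^{-1}[q]=-1/q(e)$.

If $P$ is monic with a set $E'$ of $\ell+1$ simple roots, then the coefficient
of $t^\ell$ in the Lagrange interpolation formula for $q$ gives
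\begin{equation}\label{eq:lag1}
\sum_{e\in E'}\frac{q(e)}{P'(e)}=1.
\end{equation}
Since $K(t)$ has degree at most $\ell-1$ in $t$, we also have, for any set $v$
of $\ell$ points,
\begin{equation}\label{eq:lag2}
K(t)=\sum_{e\in v}K(e)\prod_{e'\in v\setminus\{e\}}\frac{t-e'}{e-e'}.
\end{equation}

\end{document}
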